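\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\ric}{\textnormal{Ric}}
\newcommand{\rmm}{\textnormal{Rm}}
\newcommand{\tr}{\textnormal{tr}}
\newcommand{\diam}{\textnormal{Diam}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Dimensional constants and Ricci curvature estimates]{Perelman's estimates with dimensional constants and Ricci curvature bounds for the K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

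\begin{abstract}
We show that near any finite time singularity of a compact K\"ahler-Ricci flow, Perelman's estimates for the entropy, the scalar curvature and the diameter of the contracted fibres hold with constants depending only on the dimension. We also extend the curvature estimate to the full Ricci tensor. It is of Type I in $L^p$ for every finite $p$, and pointwise it is of Type I up to a factor $\exp(C\sqrt{|\log(T-t)|})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of complex dimension $n\geq 2$, and let
\begin{equation}\label{krf}
\frac{\partial\omega}{\partial t}=-\ric(\omega),\qquad \omega(0)=\omega_0,
\end{equation}
be a K\"ahler-Ricci flow whose maximal existence time $T$ is finite. We write $g=2\omega(\cdot,J\cdot)$, so that $\partial_tg=-2\ric$. By the base-point-free theorem of Hacon and Xie \cite[Theorem 1.4]{HX}, there is a surjective holomorphic map with connected fibres
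$$\Phi:X\to Y$$
onto a normal compact K\"ahler space, such that $\lim_{t\to T}[\omega(t)]=[\Phi^*\theta_Y]$ for a K\"ahler form $\theta_Y$ on $Y$. The space $Y$ is a point exactly when $X$ is Fano and $[\omega_0]=2\pi Tc_1(X)$.

Throughout the paper, $C_n$ and $c_n$ are positive constants depending only on $n$, while $C$ and $c$ may also depend on the flow. All of them may change from line to line. Our first result is the following.

\begin{theorem}\label{main1}
For every solution of (\ref{krf}) with $T<\infty$, there exists $t_*<T$ such that for all $t\in[t_*,T)$,
\begin{enumerate}
\item $\mu[g(t),\tau]\geq -C_n$ for all $0<\tau\leq T-t_*$,
\smallskip
\item $|R(\cdot,t)|\leq C_n(T-t)^{-1}$ on $X$,
\smallskip
\item $\diam(\Phi^{-1}(y),g(t))\leq C_n(T-t)^{1/2}$ for every $y\in Y$.
\end{enumerate}
Here $\mu$ is Perelman's entropy, $R$ is the scalar curvature, and the diameter is measured with the distance of $(X,g(t))$.
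\end{theorem}

Only the waiting time $t_*$ depends on $X$ and $\omega_0$, and this dependence cannot be removed because $\omega_0$ is arbitrary. Integrating along minimizing geodesics gives a Harnack estimate.

\begin{corollary}\label{harnack}
If $t\in[t_*,T)$ and a positive function $v\in C^1(X)$ satisfies $|\nabla \log v|^2_{g(t)}\leq B(T-t)^{-1}$, then on every fibre $F$ of $\Phi$,
$$\sup_F v\leq e^{C_n\sqrt B}\inf_Fv.$$
\end{corollary}

Jian, Song and Tian \cite[Theorem 1.1]{JST1} proved such an estimate when $Y$ is a point, assuming also a bound for $\partial_t\log v$, with a constant depending on $X$, $\omega_0$ and $B$.

Our second result concerns the Ricci tensor. Let $r(x,t)$ be the curvature radius, that is, the largest $r\leq\sqrt t$ such that $|\rmm|\leq r^{-2}$ on $B(x,t,r)\times[t-r^2,t]$.

\begin{theorem}\label{main2}
The time $t_*$ can be chosen so that the following hold for all $x\in X$ and $t\in[t_*,T)$, where $\lambda=T-t$.
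\begin{enumerate}
\item $\displaystyle \lambda|\ric|(x,t)\leq C_n\exp\Big(C_n\sqrt{\log_+\big(\lambda/r^2(x,t)\big)}\Big)$.
\smallskip
\item $\displaystyle \lambda^{-n}\int_{B(x,t,\sqrt\lambda)}\exp\Big(c_n\log^2\big(1+\lambda|\ric|\big)\Big)dg(t)\leq C_n$. Consequently,
$$\Big(\lambda^{-n}\int_{B(x,t,\sqrt\lambda)}|\ric|^p\,dg(t)\Big)^{1/p}\leq\frac{e^{C_np}}{\lambda}\qquad\text{for every }p\geq1.$$
\item $\displaystyle \sup_X|\ric|(\cdot,t)\leq \frac C\lambda\exp\Big(C\sqrt{\log(T/\lambda)}\Big)$. In particular,
$$\sup_X|\ric|(\cdot,t)=O\big((T-t)^{-1-\ep}\big)\qquad\text{for every }\ep>0.$$
\end{enumerate}
\end{theorem}

When $[\omega_0]=2\pi c_1(X)$ we have $T=1$, and $\tilde g(s)=(1-t)^{-1}g(t)$ with $s=-\log(1-t)$ is the normalized Fano K\"ahler-Ricci flow. The estimates then take the following form.

\begin{corollary}\label{fano}
Along the normalized K\"ahler-Ricci flow on a Fano manifold, for all large $s$ and all $p\geq 1$,
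$$|R|+\diam(X)\leq C_n,\qquad \|\ric\|_{L^p(X)}\leq e^{C_np},\qquad \sup_X|\ric|\leq e^{C\sqrt s}.$$
\end{corollary}

With constants depending on the flow, parts (2) and (3) of Theorem \ref{main1} are due to Perelman in the Fano case (see \cite{SeT}, and \cite{JST1} for another proof). Their extension to all finite time solutions was conjectured in \cite{JST2} and proved by Jian and Song \cite{JS1,JS2}, whose theorems we use. Dimensional bounds were known for smooth shrinking K\"ahler-Ricci solitons. See \cite{GPSS} for the compact case, and for the complete case J. Zhang \cite{ZhJ} (entropy) and Li and Zhang \cite{LZ} (scalar curvature and fibre diameter). These results do not cover the flow, whose blow-up limits can be singular already on Fano manifolds \cite{LTZ}. For the Ricci curvature, Tian and Zhang \cite{TZ} proved an $L^4$ bound along the Fano flow, and showed that an $L^p$ bound with $p>n$ implies the Hamilton-Tian conjecture. We are not aware of an earlier bound for any $p>4$ valid for all Fano flows. Our proof of the $L^p$ bound uses the regularity theory of \cite{Bam18}, so it does not give a new proof of that conjecture.

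The argument has three steps.
\begin{enumerate}
\item Jian and Song \cite{JS1} introduced the idea of measuring $d^c$ of the Ricci potential modulo closed one-forms in $L^2$ of a conjugate heat kernel, and they control this quantity by compactness. We add a quartic term to their energy. The modified energy satisfies a differential inequality on any compact Ricci flow, with an error given by the derivative of Perelman's entropy (Proposition \ref{key}).
\smallskip
\item We bound the entropy by counting local anticanonical sections. The use of effective very ampleness for this purpose is from \cite{ZhJ}, where it enters through the algebraic weighted volume of a soliton. Along the flow, we use Perelman's differential Harnack inequality instead. We combine it with a determinant argument as in \cite{CM,Li} and an eigenvalue count in the spirit of \cite{Dem}.
\smallskip
\item At scales above $\sqrt{T-t}$, the inequality of step (1) makes the energy forget the initial metric. At smaller scales, it shows that the energy grows more slowly than any power of the scale, which gives the Ricci curvature bounds.
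\end{enumerate}

We do not prove the pointwise Type I bound $|\ric|\leq C(T-t)^{-1}$. It remains open, as far as we know, even on Fano manifolds. Remark \ref{loss} explains where the extra factor arises.

\section{An estimate for one-forms along the Ricci flow}

In this section, $(M,g(t))$ is a Ricci flow on a compact manifold of real dimension $2n$, starting at $t=0$, and $\Box=\partial_t-\Delta$.

\subsection{Preliminary results on entropy and heat kernel bounds}

Fix $(x_0,t_0)$ and put $\tau=t_0-t$. The conjugate heat kernel measure based at $(x_0,t_0)$ is
$$d\nu_t=K\,dg(t)=(4\pi\tau)^{-n}e^{-f}dg(t).$$
It satisfies $\frac d{dt}\int u\,d\nu_t=\int\Box u\,d\nu_t$. We write $\|\cdot\|_p$ for the norm of $L^p(\nu_t)$. The pointed Nash entropy and Perelman's pointed entropy are
$$\cN_{x_0,t_0}(\tau)=\int f\,d\nu_t-n,\qquad \cW(\tau)=\int\big(\tau(|\nabla f|^2+R)+f-2n\big)d\nu_t.$$
The infimum of the last expression over all probability measures of the form $(4\pi\tau)^{-n}e^{-f}dg(t)$ is $\mu[g(t),\tau]$. Put
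$$\cD=\ric+\nabla^2f-\frac g{2\tau}.$$

By \cite{Per,HN}, $\cN_{x_0,t_0}$ is non-increasing in $\tau$, and
\begin{gather}
\mu[g(t),\tau]\leq\cW(\tau)\leq\cN_{x_0,t_0}(\tau)\leq0,\qquad \frac{d\cW}{dt}=2\tau\|\cD\|_2^2,\label{ent}\\
\tau(2\Delta f-|\nabla f|^2+R)+f-2n\leq0.\label{LYH}
\end{gather}
The inequality $\cW\leq\cN$ is equivalent to
\begin{equation}\label{Rav}
\tau\int(|\nabla f|^2+R)\,d\nu_t\leq n.
\end{equation}
We also have $f\leq\ell$, where $\ell$ is the reduced distance from $(x_0,t_0)$. Hein and Naber \cite{HN} proved the Poincar\'e and logarithmic Sobolev inequalities
\begin{equation}\label{LSI}
\Big\|u-\int u\,d\nu_t\Big\|_2^2\leq2\tau\|\nabla u\|_2^2,\qquad \int u^2\log\frac{u^2}{\|u\|_2^2}\,d\nu_t\leq4\tau\|\nabla u\|_2^2.
\end{equation}

Assume for the rest of this paragraph that $\tau R\geq-1$ on $M\times[t,t_0]$. By \cite[Proposition 3.12, Theorem 7.2]{Bam20a}, there is a point $z$, called an $H_{2n}$-center, such that
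\begin{equation}\label{gauss}
\begin{gathered}
\int d_t^2(z,\cdot)\,d\nu_t\leq C_n\tau,\\
K\leq C_n\tau^{-n}\exp\Big(-\cN_{x_0,t_0}(\tau)-\frac{d_t^2(z,\cdot)}{C_n\tau}\Big).
\end{gathered}
\end{equation}
The $W_1$-distance at time $t$ between the measures based at $(x_0,t_0)$ and $(x_0',t_0)$ is at most $d_{t_0}(x_0,x_0')$ \cite[Lemma 2.7]{Bam20a}. We will also need the moment bounds
\begin{equation}\label{mom}
\big\|f-\cN_{x_0,t_0}(\tau)-n\big\|_2^2\leq2n+2,\qquad\int e^{f/2}d\nu_t\leq e^{n+1},
\end{equation}
which are due to Bamler \cite{Bam20a,Bam20c}. The first follows from (\ref{Rav}) and (\ref{LSI}). For the second, let $Z(a)=\int e^{af}d\nu_t$. Then (\ref{LYH}) and an integration by parts give $Z'\leq(2n+1)Z$ for $0\leq a\leq 1/2$.

\begin{lemma}\label{nashmu}
If $\tau R\geq-1$ on $M\times[t-\tau,t]$, then
$$\mu[g(t),\tau]\geq\inf_{x\in M}\cN_{x,t}(\tau)-2n-2.$$
\end{lemma}

\begin{proof}
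Let $u$ be a smooth positive probability density at time $t$. Evolve it backward by the conjugate heat equation, and let $S(a)=-\int u\log u\,dg$ at time $t-a$. Then
$$S'=\int(|\nabla\log u|^2+R)u\,dg\geq-\frac1\tau.$$
By Perelman's monotonicity formula, the $\cW$-functional of $u(t)$ at scale $\tau$ is at least
$$2\tau S'(\tau)+S(\tau)-n\log(8\pi\tau)-2n.$$
The density $u(t-\tau)$ is an average of conjugate heat kernels, and $-u\log u$ is concave. Hence $S(\tau)\geq\inf_x\cN_{x,t}(\tau)+n+n\log(4\pi\tau)$, and the lemma follows.
\end{proof}

The next statement combines Bamler's estimate for the curvature radius of a time slice \cite[Theorem 1.7]{Bam18}, the backward pseudolocality theorem \cite[Theorem 1.5]{BZ}, and the upper volume bound of \cite{ZhQ}.

\begin{lemma}\label{reg}
Suppose that $2\rho^2\leq t$, that $\mu[g(t-2\rho^2),\tau]\geq-A$ for $0<\tau\leq4\rho^2$, and that $|R|\leq A\rho^{-2}$ on $M\times[t-2\rho^2,t]$. Then for every $x\in M$,
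$$\int_{B(x,t,\rho)}\Big(1+\frac\rho{r(\cdot,t)}\Big)^3dg(t)\leq C(n,A)\rho^{2n}.$$
\end{lemma}

\subsection{The differential inequality}

Let $\Delta_d=dd^*+d^*d$, and let $\beta(t)$ be a smooth family of real one-forms with
$$(\partial_t+\Delta_d)\beta=\xi.$$
If $\Box\psi=0$, then $\gamma=\beta-d\psi$ satisfies the same equation. The Ricci term in the Weitzenb\"ock formula cancels the variation of the metric, so
\begin{equation}\label{boch}
\Box|\gamma|^2=-2|\nabla\gamma|^2+2\langle\gamma,\xi\rangle\leq-|d\beta|^2+2\langle\gamma,\xi\rangle.
\end{equation}
Here two-forms have the norm $|\eta|^2=\sum_{i<j}\eta_{ij}^2$. We use the time variable $s=-\log\tau$, so that $\partial_s=\tau\partial_t$, and set
$$\delta(s)=\tau\|\cD\|_2,\qquad\ep(s)=\sqrt\tau\,\|\xi\|_4.$$
By (\ref{ent}), if $s_0$ corresponds to $\tau=\tau_0$, then
\begin{equation}\label{drop}
\int_{s_0}^\infty\delta^2\,ds\leq-\frac12\mu[g(t_0-\tau_0),\tau_0].
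\end{equation}
For $m>0$, define
\begin{equation}\label{defE}
E(s,m)=\inf_{\psi\in C^\infty(M)}\int\Big(w+\frac{w^2}m\Big)d\nu_t,\qquad w=\frac{|\beta-d\psi|^2}\tau.
\end{equation}
This function is continuous in $(s,m)$ and non-increasing in $m$.

The infimum is attained by a smooth function. Indeed, the integrand is smooth and convex in $d\psi$, and its Hessian in $d\psi$ is comparable to $1+|d\psi|^2$. So a minimizer exists in $W^{1,4}$, and it is smooth by the regularity theory for scalar nondegenerate variational problems \cite[Chapters 4 and 5]{LU}.

\begin{proposition}\label{key}
Let $C_0=e^{19}$, $0<\kappa\leq1$ and $\vartheta\in\{0,1\}$. Let $B$ be a solution of
\begin{equation}\label{ode}
B'=\vartheta\big(\|d\beta\|_2^2+1-B\big)+\Big(\frac{4\delta^2}\kappa+2C_0\kappa+6\ep\Big)B
\end{equation}
on $[s_0,s_1]$, with $B(s_0)\geq1$. If $E(s,B(s)/\kappa)\leq B(s)$ at $s=s_0$, then the same holds for all $s\in[s_0,s_1]$.
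\end{proposition}

\begin{proof}
Put $m(s)=B(s)/\kappa$ and $E(s)=E(s,m(s))$. By (\ref{ode}), we have $B\geq1$ and $m'\geq-m$. It suffices to show that the upper right derivative satisfies $D^+E<B'$ at every time at which $E=B$.

Fix such a time. Let $\psi$ be the minimizer, put $\gamma=\beta-d\psi$, and write
$$a=\|w\|_1,\qquad b=\|w\|_2,\qquad I=\tau\|\nabla w\|_2^2.$$
Thus $E=a+b^2/m$ and $E\leq m$.

\medskip
\noindent{\it Step 1: the time derivative.} Extend $\psi$ forward by the heat equation. Since $\tau|\nabla w|^2\leq4w|\nabla\gamma|^2$, formula (\ref{boch}) gives
\begin{align*}
\tau\Box w&\leq w-|d\beta|^2+2|\gamma||\xi|,\\
\tau\Box w^2&\leq2w^2-3\tau|\nabla w|^2+4w|\gamma||\xi|.
\end{align*}
By H\"older's inequality and $E\leq m$,
$$\int\Big(2+\frac{4w}m\Big)|\gamma||\xi|\,d\nu_t\leq\ep\Big(2a^{1/2}+\frac{4b^{3/2}}m\Big)\leq6\ep\sqrt E.$$
The extended function $\psi$ is a competitor in (\ref{defE}) at later times. Using $m'\geq-m$, we obtain
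\begin{equation}\label{s1}
D^+E\leq a-\|d\beta\|_2^2+\frac{3b^2-3I}m+6\ep\sqrt E.
\end{equation}

\medskip
\noindent{\it Step 2: an approximate spectral gap.} Let $q=\operatorname{div}\gamma-\langle\nabla f,\gamma\rangle$. The Euler-Lagrange equation of (\ref{defE}) is
$$\Big(1+\frac{2w}m\Big)q=-\frac2m\langle\nabla w,\gamma\rangle.$$
Since $(1+2w/m)^2\geq8w/m$ and $|\gamma|^2=\tau w$, this gives
$$\|q\|_2^2\leq\frac I{2m}.$$
Integration by parts yields the weighted Bochner identity
$$\int(\ric+\nabla^2f)(\gamma,\gamma)\,d\nu_t=\|q\|_2^2-\int\nabla_i\gamma_j\nabla_j\gamma_i\,d\nu_t.$$
The left side is at least $a/2-\delta b$. Splitting $\nabla\gamma$ into its symmetric and skew parts shows that $-\nabla_i\gamma_j\nabla_j\gamma_i\leq\frac12|d\beta|^2$. Therefore
\begin{equation}\label{s2}
a-\|d\beta\|_2^2\leq2\delta b+\frac Im.
\end{equation}

\medskip
\noindent{\it Step 3: absorbing the quartic term.} Add $\vartheta(E-\|d\beta\|_2^2)$ to both sides of (\ref{s1}). By (\ref{s2}) and $4\delta b\leq4m\delta^2+b^2/m$,
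\begin{equation}\label{s3}
D^+E+\vartheta\big(E-\|d\beta\|_2^2\big)\leq4m\delta^2+\frac{5b^2-I}m+6\ep\sqrt E.
\end{equation}
Apply (\ref{LSI}) to $w$, and then Jensen's inequality for the probability measure $b^{-2}w^2d\nu_t$. This gives
$$4I\geq\int w^2\log\frac{w^2}{b^2}\,d\nu_t\geq2b^2\log\frac ba.$$
Hence
$$5b^2-I\leq a^2\sup_{x>0}x^2\Big(5-\frac12\log x\Big)\leq C_0a^2.$$
Finally, $a\leq E=B=\kappa m$ and $B\geq1$. So (\ref{s3}) implies
$$D^+E\leq\vartheta\big(\|d\beta\|_2^2-B\big)+\Big(\frac{4\delta^2}\kappa+C_0\kappa+6\ep\Big)B<B'.\qedhere$$
\end{proof}

\section{The Ricci potential}

We return to (\ref{krf}) and rescale so that $T=1$. With our conventions, $\Delta=\tr_\omega\ddbar$ and $R=\tr_\omega\ric(\omega)$. Let $\theta=\Phi^*\theta_Y$, and choose a volume form $\Omega$ with $\ric(\Omega)=\omega_0-\theta$. Then
$$\omega(t)=(1-t)\omega_0+t\theta+\ddbar\varphi,\qquad\partial_t\varphi=\log\frac{\omega^n}\Omega,\qquad\varphi(0)=0.$$
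The Ricci potential $U=(1-t)\partial_t\varphi+\varphi+nt$ satisfies
\begin{equation}\label{U}
\ddbar U=\omega-(1-t)\ric(\omega)-\theta,\qquad\Box U=\tr_\omega\theta.
\end{equation}

We use the following estimates, whose constants depend on the flow. They are proved in \cite[Theorem 1.1, Proposition 2.1, Lemma 4.1]{JS1} and \cite[Theorem 1.1, Section 3]{JS2}.

\begin{theorem}[Jian-Song]\label{JS}
There exist $C$ and $N_0$ such that on $X\times[0,1)$,
\begin{gather*}
\theta\leq C\omega,\qquad|\nabla U|\leq C,\qquad-C\leq R\leq\frac C{1-t},\\
C^{-1}(1-t)^{N_0}\Omega\leq\omega^n\leq C\Omega,\qquad\omega\leq C(1-t)^{-N_0}\omega_0,
\end{gather*}
and $\diam(\Phi^{-1}(y),g(t))\leq C\sqrt{1-t}$ for every $y\in Y$.
\end{theorem}

In particular, $\omega(t)$ and $\omega_0$ are equivalent up to a power of $1-t$. The interior estimates of Sherman and Weinkove \cite[Theorem 1.1]{ShW} bound the first derivatives and the curvature of $\omega(t)$ by a power of the constant in this equivalence. After increasing $N_0$, we therefore have
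\begin{equation}\label{poly}
|\nabla^{g(0)}g(t)|+|\rmm(g(t))|\leq C(1-t)^{-N_0}.
\end{equation}
Perelman's monotonicity formula also gives $\mu[g(t),\tau]\geq-C$ for all $t\in[0,1)$ and $\tau\leq4$.

We now localize over $Y$. Choose finitely many triples of open sets $V''\Subset V'\Subset V$ in $Y$ such that the sets $V''$ cover $Y$, each $V$ is connected and Stein, and $\theta_Y=\ddbar\phi_V$ on $V$. For each triple, choose a smooth function $0\leq\chi\leq1$ with compact support in $V$ and equal to $1$ on $V'$. If $Y$ is a point, all these sets are $Y$ and $\chi=1$.

We write $X_V=\Phi^{-1}(V)$ and identify functions on $Y$ with their pullbacks. Since $\theta\leq C\omega$, every smooth function $\psi$ on $Y$ satisfies
\begin{equation}\label{schw}
|\nabla\psi|+|\ddbar\psi|\leq C(\psi)\qquad\text{on }X\times[0,1).
\end{equation}
Given a base point $(x_0,t_0)$, we always work with a triple for which $\Phi(x_0)\in V''$.

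\begin{lemma}\label{conc}
There exist $c,C>0$, independent of $(x_0,t_0)$, such that for $0<\tau\leq \min(c,t_0)$,
$$K\leq C\tau^{-n}\ \text{ on }X,\qquad K\leq Ce^{-c/\tau}\ \text{ on }X\setminus X_{V'}.$$
In particular, $f\geq-C$ and $\nu_t(X\setminus X_{V'})\leq Ce^{-c/\tau}$.
\end{lemma}

\begin{proof}
The first bound follows from (\ref{ent}) and (\ref{gauss}). Let $\psi$ be a smooth function on $Y$ that vanishes on $V''$ and equals $1$ outside $V'$. By (\ref{schw}), $|\int\psi\,d\nu_t|\leq C\tau$. Hence $|\psi(z)|\leq C\sqrt\tau$ at an $H_{2n}$-center $z$. For small $\tau$, the gradient bound for $\psi$ then gives $d_t(z,X\setminus X_{V'})\geq c$, and (\ref{gauss}) gives the second bound. The last assertion holds because the volume of $(X,g(t))$ is bounded.
\end{proof}

\section{Lower bound of the entropy}

In this section, we prove part (1) of Theorem \ref{main1}.

\begin{proposition}\label{entropy}
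There exists $\sigma>0$, depending on the flow, such that
$$\cN_{x_0,t_0}(\tau)\geq-C_n,\qquad\mu[g(t_0),\tau]\geq-C_n$$
for all $x_0\in X$, $t_0\in[1-\sigma,1)$ and $0<\tau\leq\sigma$.
\end{proposition}

\subsection{Anticanonical sections}

We recall Takayama's embedding theorem \cite{Tak}. If $L$ is a positive line bundle on a weakly $1$-complete manifold $Z$ of dimension $n$, and $j>n(n+1)/2$, then $Z$ is embedded in projective space by sections of $(K_Z\otimes L^j)^{n+2}$.

The manifold $X_V$ is weakly $1$-complete, since it is proper over a Stein space. The bundle $K_X^{-1}$ is positive on $X_V$, since $\ric(e^{-\phi_V}\Omega)=\omega_0$. Hence $X_V$ is embedded by sections of $K_X^{-k_0}$, where
$$k_0=\tfrac12n(n+1)(n+2)\geq3.$$
We can therefore cover the closure of $X_{V'}$ by finitely many coordinate balls $\mathbb B\Subset X_V$ of the following kind. For each $\mathbb B$, there are $S_0,\dots,S_n\in H^0(X_V,K_X^{-k_0})$ such that $S_0$ does not vanish on $\overline{\mathbb B}$ and $z_i=S_i/S_0$ are the coordinates near $\overline{\mathbb B}$.

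For an integer $d\geq1$, put
$$k=k_0d,\qquad N=\binom{n+d}n.$$
Given a base point and a time $t$, we equip $K_X^{-k}$ with the Hermitian metric
$$|S|_h^2=|S|_{\omega(t)}^2K^{k+1}.$$
Let $\nabla$ be its Chern connection, and consider the self-adjoint operator
$$H=\tau\nabla^*\nabla+(k+1)f$$
on the Hilbert space $L^2(X,K_X^{-k};h,dg(t))$.

\begin{lemma}\label{sections}
Fix $d$. If $\sigma>0$ is small enough, depending on $d$ and the flow, then for every $x_0\in X$ and $t_0\in[1-\sigma,1)$ there exist $\tau\in[\sigma,\sqrt\sigma]$ and smooth orthonormal sections $u_1,\dots,u_N$ at time $t_0-\tau$ such that
$$\frac1N\sum_{j=1}^N\langle Hu_j,u_j\rangle\leq4n(k+1).$$
\end{lemma}

\begin{proof}
In this proof, $c$ and $C$ may depend on $d$, but not on $x_0$, $t_0$ or $\sigma$. Put $t_1=t_0-\sigma$. By Lemma \ref{conc}, one of our finitely many balls satisfies $\nu_{t_1}(\mathbb B\cap X_{V'})\geq c$.

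Let $W$ be the space of homogeneous polynomials of degree $d$ in the corresponding sections $S_0,\dots,S_n$. Each $S\in W$ equals $P(z)S_0^d$ on $\mathbb B$, where $\deg P\leq d$. So $\dim W=N$, and $\|S\|=\sup_{\mathbb B}|P|$ is a norm on $W$. Define Hermitian forms on $W$ by
$$Q_t(S)=\int_X\chi^2|S|_h^2\,dg(t).$$
If $d\nu_t=p\,dz$ in local coordinates, then $|S|_h^2dg(t)$ equals $p^{k+1}dz$ times a function independent of $t$.

\medskip
\noindent{\it Step 1: bounds at the endpoints.} Since $\omega^n\leq C\Omega$ and $K\leq C\tau^{-n}$,
\begin{equation}\label{Qup}
Q_t(S)\leq C\tau^{-nk}\|S\|^2.
\end{equation}
The Remez inequality \cite{BG}, applied to the real polynomial $|P|^2$, shows that the set $\{|P|\leq a\|S\|\}\subset\mathbb B$ has Lebesgue measure at most $Ca^{1/d}$. Since $2/k<1/d$, it follows that $\int_{\mathbb B}|P|^{-2/k}dz\leq C\|S\|^{-2/k}$. At time $t_1$, H\"older's inequality gives
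$$c\leq\int_{\mathbb B\cap X_{V'}}p\,dz\leq\Big(\int_{\mathbb B\cap X_{V'}}|P|^2p^{k+1}dz\Big)^{\frac1{k+1}}\Big(\int_{\mathbb B}|P|^{-2/k}dz\Big)^{\frac k{k+1}}.$$
Therefore
\begin{equation}\label{Qlow}
Q_{t_1}(S)\geq c\|S\|^2.
\end{equation}

\medskip
\noindent{\it Step 2: the evolution of $Q_t$.} The conjugate heat equation gives $\partial_t\log p=\Delta f-|\nabla f|^2$. The curvature of $h$ has trace $\Theta=kR+(k+1)\Delta f$. By (\ref{LYH}),
$$(k+1)\tau\,\partial_t\log p\leq(k+1)(2n-f)-\tau\Theta-\tau R.$$
For holomorphic $S$, we have $\Delta|S|_h^2=2|\nabla S|_{g,h}^2-\Theta|S|_h^2$. Thus
\begin{align*}
\int\chi^2\Theta|S|_h^2\,dg
&\geq\int|\nabla(\chi S)|^2dg-\int\big(2|\nabla\chi|^2+\Delta\chi^2\big)|S|_h^2\,dg\\
&\geq\int|\nabla(\chi S)|^2dg-Ce^{-c/\tau}\|S\|^2,
\end{align*}
where we used (\ref{schw}) and Lemma \ref{conc}. For small $\sigma$ we have $\tau R\geq-1$. So for $\tau\in[\sigma,\sqrt\sigma]$,
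\begin{equation}\label{Qev}
\begin{split}
\tau\frac d{dt}Q_t(S)\leq{}&-\langle H(\chi S),\chi S\rangle+\big(2n(k+1)+1\big)Q_t(S)\\
&+Ce^{-c/\sqrt\sigma}\|S\|^2.
\end{split}
\end{equation}
Since $f\geq-C$, the first term on the right is at most $CQ_t(S)$. Integrating from $t$ to $t_1$ and using (\ref{Qlow}), we find
$$c\|S\|^2\leq\sigma^{-C}\big(Q_t(S)+Ce^{-c/\sqrt\sigma}\|S\|^2\big).$$
For small $\sigma$, this gives $Q_t(S)\geq\sigma^C\|S\|^2$ on the whole interval. In particular, the last term in (\ref{Qev}) is at most $Q_t(S)$.

\medskip
\noindent{\it Step 3: the choice of time.} By (\ref{Qup}) and (\ref{Qlow}),
$$\log\det Q_{t_0-\sigma}-\log\det Q_{t_0-\sqrt\sigma}\geq-N\Big(\frac{nk}2\log\frac1\sigma+C\Big).$$
In the variable $s=-\log\tau$, this time interval has length $\frac12\log\frac1\sigma$. So for small $\sigma$ it contains a time $t$ at which
$$\tau\frac d{dt}\log\det Q_t\geq-N(nk+1).$$
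Take a $Q_t$-orthonormal basis of $W$, and let $u_1,\dots,u_N$ be its elements multiplied by $\chi$. Summing (\ref{Qev}) over this basis gives
$$\frac1N\sum_j\langle Hu_j,u_j\rangle\leq nk+1+2n(k+1)+2\leq4n(k+1).\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{entropy}}

\begin{proof}
We will choose a constant $\Lambda\geq1$, then $d$, and then $\sigma$. In this proof, $C$ is independent of all three. Let $\tau$ and $t=t_0-\tau$ be given by Lemma \ref{sections}. Note that $\tau\leq1-t\leq2\tau$. Put
$$\alpha=\frac3{4(k+1)}.$$
By the spectral theorem and Jensen's inequality,
$$\operatorname{Tr}e^{-\alpha H}\geq\sum_j\exp\big(-\alpha\langle Hu_j,u_j\rangle\big)\geq e^{-3n}N\geq c_n\alpha^{-n}.$$
Let $p_a$ be the heat kernel of the fixed metric $g(t)$ at time $a$. The Golden-Thompson inequality \cite{Sim} and the domination of the heat kernel of $\nabla^*\nabla$ by the scalar heat kernel \cite{HSU} give
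$$\operatorname{Tr}e^{-\alpha H}\leq\int_Xp_{\alpha\tau}(x,x)e^{-3f/4}dg(t).$$
Combining these inequalities, we obtain
\begin{equation}\label{count}
c_n\leq\int_X(\alpha\tau)^np_{\alpha\tau}(x,x)\,e^{f/4}\,d\nu_t.
\end{equation}

We estimate the heat kernel in two ways. First, $\mu[g(t),a]\geq-C$ and $aR\leq C$ for $0<a\leq\tau$. Hence
$$\int u^2\log u^2\,dg\leq4a\int|\nabla u|^2dg-n\log a+C$$
whenever $\int u^2dg=1$ and $0<a\leq\tau$. By Davies' theorem \cite[Section 2.2]{Dav}, for large $d$ we have
$$(\alpha\tau)^np_{\alpha\tau}(x,x)\leq C\qquad\text{on }X.$$

Second, let $G=\{x:r(x,t)\geq C_1\sqrt{\alpha\tau}\}$, where $C_1\geq1$ depends only on the flow. By Perelman's noncollapsing theorem and the Cheeger-Gromov-Taylor estimate, we can fix $C_1$ so that the injectivity radius at every $x\in G$ exceeds $\sqrt{\alpha\tau}$. Also $|\rmm|\leq(\alpha\tau)^{-1}$ on $B(x,t,\sqrt{\alpha\tau})$. The local parabolic mean value inequality and $\int p_a(x,\cdot)\,dg=1$ then give
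$$(\alpha\tau)^np_{\alpha\tau}(x,x)\leq C_n\qquad\text{on }G.$$

By (\ref{count}), (\ref{mom}) and the Cauchy-Schwarz inequality,
\begin{equation}\label{count2}
c_n\leq C_n\int e^{f/4}d\nu_t+C\,\nu_t(X\setminus G)^{1/2}.
\end{equation}
To bound the last term, let $z$ be an $H_{2n}$-center. If $\sigma$ is small compared with $\Lambda^{-2}$, Theorem \ref{JS} allows us to apply Lemma \ref{reg} to $B(z,t,\Lambda\sqrt\tau)$ with $A=C\Lambda^2$. Using also (\ref{gauss}) and $K\leq C\tau^{-n}$, we get
$$\nu_t(X\setminus G)\leq C_n\Lambda^{-2}+C(\Lambda)\alpha^{3/2}.$$
Now fix $\Lambda$, and then $d$, so large that the last term in (\ref{count2}) is at most half of the left side. For all small $\sigma$, it follows that
$$\int e^{f/4}d\nu_t\geq c_n.$$

Write $\cN=\cN_{x_0,t_0}(\tau)$, and suppose that $\cN\leq-4n$. By (\ref{mom}) and Chebyshev's inequality, $\nu_t(\{f\geq\cN/2\})\leq C_n\cN^{-2}$. Using (\ref{mom}) once more,
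$$c_n\leq\int e^{f/4}d\nu_t\leq e^{\cN/8}+\frac{C_n}{|\cN|}.$$
Hence $\cN\geq-C_n$. Since $\tau\geq\sigma$, monotonicity gives the same bound at all scales up to $\sigma$. The bound for $\mu$ follows from Lemma \ref{nashmu}.
\end{proof}

\section{Upper bound of the Ricci curvature}

\subsection{An integral estimate}

Both main theorems rest on the following estimate.

\begin{proposition}\label{integral}
There exists $\lambda_0>0$, depending on the flow, such that the following holds. If $x_0\in X$, $\lambda=1-t_0\leq\lambda_0$ and $0<\rho\leq\sqrt\lambda$, then
$$\frac{\lambda^2}{\rho^2}\int_{t_0-\rho^2}^{t_0}\int_X|\ric|^2\,d\nu_t\,dt\leq C_n\exp\Big(C_n\sqrt{\log(\lambda/\rho^2)}\Big).$$
\end{proposition}

\begin{proof}
We consider only times with $\tau\leq\lambda^{1/4}$, and decrease $\lambda_0$ whenever necessary. Let $d^c=\sqrt{-1}(\dbar-\partial)$, and put
$$\beta=\tfrac12d^c(U+\chi\phi_V),\qquad\theta'=\theta-\ddbar(\chi\phi_V).$$
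Since $d^c$ commutes with $\Delta_d$, the identities (\ref{U}) give
\begin{equation}\label{dbeta}
d\beta=\omega-(\lambda+\tau)\ric(\omega)-\theta',\qquad\xi=\tfrac12d^c\,\tr_\omega\theta'.
\end{equation}
By Theorem \ref{JS} and (\ref{schw}), $|\beta|\leq C$.

The forms $\theta'$ and $\xi$ vanish on $X_{V'}$. By Theorem \ref{JS} and (\ref{poly}), they are bounded elsewhere by a fixed power of $\lambda^{-1}$. On the other hand, $\nu_t(X\setminus X_{V'})\leq C\exp(-c\lambda^{-1/4})$ by Lemma \ref{conc}. So for small $\lambda$,
\begin{equation}\label{small}
\|\theta'\|_2\leq1,\qquad\|\xi\|_4\leq1,\qquad\ep\leq\frac1{24},\qquad\int\ep\,ds\leq1.
\end{equation}
Let $s_0,s_1,s_2$ correspond to $\tau=\lambda^{1/4},\lambda,\rho^2$ respectively. By (\ref{drop}) and Proposition \ref{entropy},
\begin{equation}\label{drop2}
\int_{s_0}^\infty\delta^2\,ds\leq C_n.
\end{equation}

\medskip
\noindent{\it Step 1: scales above $\sqrt\lambda$.} We have
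\begin{equation}\label{Rev}
\frac d{dt}\int R\,d\nu_t=2\|\ric\|_2^2.
\end{equation}
By (\ref{Rav}) and $\tau R\geq-1$, the integral of $\tau^2\|\ric\|_2^2\,ds$ over any subinterval of $[s_0,s_1]$ of length at most one is bounded by $C_n$. On $[s_0,s_1]$ we have $\lambda+\tau\leq2\tau$. By (\ref{dbeta}) and (\ref{small}), the same bound therefore holds for the integral of $\|d\beta\|_2^2\,ds$.

Apply Proposition \ref{key} on $[s_0,s_1]$ with $\vartheta=1$ and $\kappa=\kappa_0:=1/(8C_0)$. Taking $\psi=0$ in (\ref{defE}) shows that we may start from $B(s_0)=C\lambda^{-1/4}$. By (\ref{ode}) and (\ref{small}),
$$B'\leq\Big(32C_0\delta^2-\frac12\Big)B+\|d\beta\|_2^2+1.$$
Since $s_1-s_0=\frac34\log\frac1\lambda$, the bound (\ref{drop2}) gives
\begin{align*}
B(s_1)&\leq C_n\Big(\lambda^{3/8}B(s_0)+\int_{s_0}^{s_1}e^{-(s_1-s)/2}\big(\|d\beta\|_2^2+1\big)ds\Big)\\
&\leq C\lambda^{1/8}+C_n.
\end{align*}
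Thus $B(s_1)\leq C_n$ for small $\lambda$.

\medskip
\noindent{\it Step 2: scales below $\sqrt\lambda$.} Let $L=s_2-s_1=\log(\lambda/\rho^2)$. Apply Proposition \ref{key} on $[s_1,s_2]$ with $\vartheta=0$ and $\kappa=\kappa_0(1+L)^{-1/2}$, starting from the value $B(s_1)$ of Step 1. This is allowed because $E$ is non-increasing in $m$. By (\ref{small}) and (\ref{drop2}),
\begin{equation}\label{deep}
B(s_2)\leq B(s_1)\exp\Big(\frac{C_n}\kappa+2C_0\kappa L+6\Big)\leq C_ne^{C_n\sqrt L}.
\end{equation}

\medskip
\noindent{\it Step 3: the energy estimate.} Write $B=B(s_2)\geq1$. At time $t_0-\rho^2$, there is a function $\psi$ such that $\gamma=\beta-d\psi$ satisfies $\|\gamma\|_2^2\leq\rho^2B$. Extend $\psi$ by the heat equation. By (\ref{boch}) and (\ref{small}),
$$\frac d{dt}\|\gamma\|_2^2\leq-\|d\beta\|_2^2+2\|\gamma\|_2.$$
Hence $\|\gamma\|_2\leq\rho\sqrt B+\rho^2$ up to time $t_0$, and
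$$\int_{t_0-\rho^2}^{t_0}\|d\beta\|_2^2\,dt\leq5\rho^2B.$$
By (\ref{dbeta}) and (\ref{small}), $\lambda^2\|\ric\|_2^2\leq C_n(1+\|d\beta\|_2^2)$. The proposition now follows from (\ref{deep}).
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

\begin{proof}
Part (1) is contained in Proposition \ref{entropy}.

For part (2), integrate (\ref{Rev}) over $[t_0-\lambda,t_0]$. By (\ref{Rav}) and Proposition \ref{integral} with $\rho=\sqrt\lambda$,
$$R(x_0,t_0)=\int R\,d\nu_{t_0-\lambda}+2\int_{t_0-\lambda}^{t_0}\|\ric\|_2^2\,dt\leq\frac{C_n}\lambda.$$
The lower bound $R\geq-C$ gives $R\geq-1/\lambda$ for small $\lambda$.

For part (3), we follow the distance comparison of \cite[Section 4]{JS2} and keep track of the constants. Let $t_*\leq t<t_0<1$ and $x_0\in X$. By part (2), the constant curve gives
$$f(x_0,t)\leq\ell(x_0,t)\leq\frac1{2\sqrt\tau}\int_0^\tau\sqrt a\,\frac{C_n}a\,da\leq C_n.$$
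Comparing with (\ref{gauss}) and using Proposition \ref{entropy}, we see that $x_0$ lies within distance $C_n\sqrt\tau$ of an $H_{2n}$-center. So the $W_1$-distance at time $t$ between $\nu_t$ and the Dirac measure at $x_0$ is at most $C_n\sqrt\tau$. The monotonicity of the $W_1$-distance now gives
$$d_t(x_0,x_0')\leq d_{t_0}(x_0,x_0')+C_n\sqrt{t_0-t}\qquad\text{for all }x_0,x_0'\in X.$$
If $x_0$ and $x_0'$ lie in the same fibre, the first term on the right tends to zero as $t_0\to1$, by Theorem \ref{JS}. This proves part (3).
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

\begin{proof}
Let $\rho=\min\{r(x_0,t_0),\sqrt\lambda\}$. On $B(x_0,t_0,\rho)\times[t_0-\rho^2,t_0]$ we have $|\rmm|\leq\rho^{-2}$, and so
$$\Box|\ric|^2\leq-2|\nabla\ric|^2+C_n\rho^{-2}|\ric|^2.$$
Take the product of a linear function of time and a cutoff of $d_t(x_0,\cdot)$ at scale $c_n\rho$. This gives a Lipschitz function $0\leq\zeta\leq1$, supported in the above parabolic ball, with $\zeta(x_0,t_0)=1$ and $\zeta(\cdot,t_0-\rho^2)=0$. By Laplacian comparison, it satisfies
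$$|\nabla\zeta|^2\leq C_n\rho^{-2},\qquad\Box\zeta\leq C_n\rho^{-2}$$
in the sense of distributions. Hence $\Box(\zeta^2|\ric|^2)\leq C_n\rho^{-2}|\ric|^2$. Integrating against $d\nu_t\,dt$, we obtain
$$|\ric|^2(x_0,t_0)\leq\frac{C_n}{\rho^2}\int_{t_0-\rho^2}^{t_0}\int_X|\ric|^2\,d\nu_t\,dt.$$
Part (1) now follows from Proposition \ref{integral}.

Part (1) implies that, for a sufficiently small $c_n$,
\begin{equation}\label{pt}
\exp\Big(c_n\log^2\big(1+\lambda|\ric|\big)\Big)\leq C_n\Big(1+\frac\lambda{r^2}\Big).
\end{equation}
By Theorem \ref{main1}, after increasing $t_*$, Lemma \ref{reg} applies with $\rho=\sqrt\lambda$ and $A=C_n$. Integrating (\ref{pt}) proves the first inequality of part (2). The second follows from the elementary bound $x^p\leq\exp\big(p^2/(4c_n)+c_n\log^2x\big)$ for $x>0$.

Finally, (\ref{poly}) gives $r^2(x,t)\geq c\lambda^{N_0}$ for $t\geq t_*$, so part (3) follows from part (1).
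\end{proof}

Corollary \ref{fano} follows by rescaling. For its $L^p$ bound, we integrate (\ref{pt}) using Lemma \ref{reg} with $\rho=C_n\sqrt\lambda$, for which the ball is all of $X$.

\begin{remark}\label{loss}
The exponential factor in Theorem \ref{main2} arises only in (\ref{deep}). For a shrinking soliton, the inequality (\ref{s2}) is an equality on Killing fields, up to the quartic correction, so there is no spare decay to absorb the error $\delta$. Perelman's monotonicity bounds $\int\delta^2ds$, and this allows $\int\delta\,ds$ to be of order $\sqrt L$ on an interval of length $L$. To remove the factor by this method, one would need better decay of $\delta$, such as that given by a \L ojasiewicz inequality near singular Ricci-flat K\"ahler cones. We have not proved such an inequality.
\end{remark}

\end{document}
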